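\documentclass[12pt]{article}

\usepackage{amsthm,amsmath,amsfonts,amssymb}
\usepackage{cite}
\usepackage{fullpage}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}

\newcommand{\F}{\mathbb{F}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Gq}[2]{\genfrac{[}{]}{0pt}{}{#1}{#2}_q}
\newcommand{\Span}[1]{\langle #1\rangle}
\newcommand{\one}{\mathbf{1}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\lmax}{\lambda_{\max}}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\im}{im}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\tr}{tr}
\renewcommand{\le}{\leqslant}
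\renewcommand{\ge}{\geqslant}

\title{\bf Designs over Finite Fields Exist for All\\
Admissible Indices in Polynomial Dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
\noindent
A simple $t$-$(n,k,\lambda)$ design over $\F_q$ is a set of
$k$-dimensional subspaces of $\F_q^n$ that covers every $t$-dimensional
subspace exactly $\lambda$ times. The obvious divisibility conditions are
known to suffice for existence when $n$ is large in terms of $q$, $k$, and
$\lambda$. We prove that they suffice as soon as $n\ge k^c$, where $c$ is an
absolute constant. This holds over every finite field, and for every
$\lambda$ from $1$ up to the index of the trivial design. In particular, it
determines the least number of blocks of a design throughout this range.
\end{abstract}

\section{Introduction}

Let $V=\F_q^n$, and let $1\le t<k<n$. We refer to the $k$-dimensional
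subspaces ($k$-subspaces) of $V$ as \emph{blocks}. A
\emph{$t$-$(n,k,\lambda)$ design over $\F_q$} is a family of blocks in which
every $t$-subspace of $V$ is covered exactly $\lambda$ times. It is
\emph{simple} if no block occurs twice. The set of all blocks is the
\emph{trivial} design, whose index is $\lmax=\Gq{n-t}{k-t}$. Counting the
blocks through a fixed $j$-subspace shows that a design can exist only if
\begin{equation}\label{eq:div}
\Gq{k-j}{t-j}\quad\text{divides}\quad\lambda\Gq{n-j}{t-j}
\qquad\text{for } j=0,1,\ldots,t-1 .
\end{equation}
We call $\lambda$ \emph{admissible} if \eqref{eq:div} holds and
$1\le\lambda\le\lmax$.

Designs over finite fields go back to Cameron~\cite{Cam} and
Delsarte~\cite{Del76}, and Thomas~\cite{Tho} gave the first nontrivial simple
ones with $t\ge2$. Ray-Chaudhuri and Singhi~\cite{RCS} showed that
\eqref{eq:div} is sufficient when $n\ge k+t$ if blocks may have negative
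multiplicities. The $q$-analog of Teirlinck's theorem~\cite{Tei} is due to
Fazeli, Lovett, and Vardy~\cite{FLV}. Using the method of Kuperberg, Lovett,
and Peled~\cite{KLP}, they proved that for $k>12(t+1)$ and $n\ge ckt$ there is
a nontrivial simple design with at most $q^{12(t+1)n}$ blocks. Their bound on
$n$ does not involve $q$, but the index is exponential in $n$. At the other
extreme, designs with $\lambda=1$ ($q$-Steiner systems) and $t\ge 2$ were
first found in~\cite{BEOVW}. Keevash, Sah, and Sawhney~\cite{KSS} then proved
that \eqref{eq:div} suffices for a simple design when $n$ is sufficiently
large in terms of $q$, $k$, and $\lambda$. A recent preprint~\cite{STS} is
devoted to the case $t=2$, $k=3$, $\lambda=1$. We obtain every admissible
index, under a bound on $n$ that is polynomial in $k$ and free of $q$ and
$\lambda$.

\begin{theorem}\label{thm:main}
There are absolute constants $c_1,c_2$ with the following property. Let $q$
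be a prime power, let $1\le t<k$, and let $\lambda$ be admissible. Then a
simple $t$-$(n,k,\lambda)$ design over $\F_q$ exists if either
\begin{itemize}
\item[\rm(a)] $n\ge k^{c_1}$, or
\item[\rm(b)] $n\ge c_2kt$ and
$\min\{\lambda,\lmax-\lambda\}\ge(nq^{kt})^{c_2}$.
\end{itemize}
\end{theorem}

Part (a) is the main result. Since the conditions \eqref{eq:div} are
necessary, it settles the existence problem for $n\ge k^{c_1}$. Part (b) is an
easier step in its proof. We record it because it makes
Theorem~\ref{thm:main} contain the theorem of~\cite{FLV}. Indeed, every
multiple of $\prod_{j=1}^t(q^{k-t+j}-1)<q^{kt}$ satisfies \eqref{eq:div}.
Hence for all $k>t$ and $n\ge ckt$, with $c$ a large enough constant, there
is a nontrivial simple design with at most $q^{(t+1)n}$ blocks.

The proof of (a) uses absorption, in the form developed by
Keevash~\cite{Kee14,Kee24} and adapted to subspaces in~\cite{KSS}. From these
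papers we take the idea of an algebraic template, whose blocks are defined
over an extension field in~\cite{KSS}, as well as the splitting and
elimination of signed blocks and the greedy choice of generators for a
lattice. In those papers, most of the design comes from a random greedy
process. We cannot use such a process, because a block contains about
$q^{t(k-t)}$ subspaces of dimension $t$ and $q$ may be arbitrarily large
compared with $n$. Instead, our template itself covers almost everything.

Two new ingredients make this possible. The first is an exact algebraic
decomposition of a certain set of $t$-subspaces in dimension $k^{O(1)}$
(Lemma~\ref{lem:tile}). It serves the same purpose as the index-reducing
constructions of Wilson~\cite{Wil} and Blanchard~\cite{Bla}, and was suggested
by the perfect randomized encodings of Ishai and Kushilevitz~\cite{IK}. The
second is a tree of random linear maps, which places copies of this
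decomposition in $V$ so that the uncovered part is sparse around
\emph{every} $(t-1)$-subspace.

We have not tried to optimize $c_1$, and our argument does not reach small
indices in the whole range $n\ge ckt$ of~\cite{FLV}. We leave the following
problem open:
\begin{equation}\tag{$\star$}
\textit{Does every admissible index occur whenever $n\ge ck$?}
\end{equation}

Section~\ref{sec:prelim} sets up notation and two elementary identities.
Section~\ref{sec:tools} states the known theorems that we use.
Theorem~\ref{thm:main} is proved in Section~\ref{sec:main}, except for three
lemmas whose proofs occupy Section~\ref{sec:technical}.

\section{Preliminaries}\label{sec:prelim}

Throughout, implied constants are absolute, and
\[
a=k-t,\qquad K=\Gq{k}{t},\qquad \mu=nq^{kt},\qquad Q=q^k,\qquad L=\F_Q .
\]
Subspaces, dimensions, linear maps, and tensor products are over $\F_q$ unless
$L$ is mentioned. The notation $\Span{\cdot}$ always means the span over $L$.
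We often use the bound $\Gq{N}{j}\le q^{jN}$.

An \emph{$s$-chain} is a formal integer combination of $s$-subspaces. We
identify a set of subspaces with its sum, and write $\|c\|$ for the largest
absolute value of a coefficient of $c$. The linear map $\partial_j$ sends a
subspace to the sum of its $j$-subspaces. On $s$-chains,
\begin{equation}\label{eq:dd}
\partial_i\partial_j=\Gq{s-i}{j-i}\partial_i\qquad\text{for } i\le j\le s .
\end{equation}
Put $\partial=\partial_t$. For a space $X$, let $\one_X$ be the sum of its
$t$-subspaces, and let $\cL(X)$ be the group of all $\partial c$, where $c$ is
a $k$-chain in $X$. A set $\cD$ of blocks \emph{decomposes} a set $\cT$ of
$t$-subspaces if $\partial\cD=\cT$. A simple design is a set $\cD$ with
$\partial\cD=\lambda\one_V$.

Our first identity is the local decodability property of~\cite{FLV}, with a
smaller modulus. Set
\[
m=q^{kt}\prod_{j=1}^t(q^{a+j}-1)\le q^{2kt}.
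\]

\begin{lemma}\label{lem:decode}
Let $T$ be a $t$-subspace of a $(k+t)$-space $H$. Then $mT=\partial c$ for a
$k$-chain $c$ in $H$ whose coefficients have total absolute value $q^{O(kt)}$.
\end{lemma}

\begin{proof}
For an $i$-subspace $I\subset T$, let $c_I$ be the sum of the blocks in $H$
that meet $I$ trivially. The coefficient of $T'\subset H$ in $\partial c_I$ is
$q^{ai}\Gq{k-i}{a}$ if $T'\cap I=0$, and is zero otherwise. Put
\[
c=m\sum_{I\subset T}
\frac{(-1)^iq^{\binom i2-i(t-1)}}{q^{ai}\Gq{k-i}{a}}\;c_I,
\qquad\text{where } i=\dim I .
\]
This chain is integral and has the stated size. If $\dim(T\cap T')=l$, then
$q^{li}\Gq{t-l}{i}$ of the $i$-subspaces of $T$ meet $T'$ trivially. By the
$q$-binomial theorem, the coefficient of $T'$ in $\partial c$ is
$m\prod_{r=0}^{t-l-1}(1-q^{r+l-t+1})$. This is $m$ for $l=t$, and $0$ for
$l<t$.
\end{proof}

Next we recall the facts behind the Delsarte--Gabidulin
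codes~\cite{Del78,Gab}. They follow from the invertibility of the Moore matrix
$(x_i^{q^j})$ of linearly independent field elements $x_i$. Let $W$ be an
$L$-space. Every linear map $\psi:L\to W$ has a unique expression
\[
\psi(x)=\sum_{j=0}^{k-1}x^{q^j}\psi_j\qquad(\psi_j\in W),
\]
and $\Span{\psi(L)}=\Span{\psi_0,\ldots,\psi_{k-1}}$. We call
$\psi_t,\ldots,\psi_{k-1}$ the \emph{high coefficients} of $\psi$, and say
that $\psi$ is \emph{low} if they vanish. For every $t$-subspace $S\subset L$,
\begin{equation}\label{eq:interp}
\text{each linear map $S\to W$ extends to a unique low map $\psi$, and }
\Span{\psi(S)}=\Span{\psi(L)} .
\end{equation}

Now let $\pi:V\to V'$ be a linear surjection whose kernel $N$ has dimension at
least $k$, and let $B'$ be a block in $V'$. After choosing a splitting of
$\pi$, the blocks that map onto $B'$ are the graphs of the linear maps
$B'\to N$. Regard $N$ as a field containing a copy of $B'$. The cosets of the
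space of maps $\sum_{j<t}u_jx^{q^j}$, $u_j\in N$, divide these graphs into
$|N|^a$ classes, which we call the \emph{lifts} of $B'$. Each lift decomposes
the set of $t$-subspaces that $\pi$ maps injectively into $B'$.

Our second identity is a version of the subspace exchange of~\cite{KSS}. Let
$B$ be a block, let $b:L\to B$ be an isomorphism, and let $1\le r\le a$. Put
$\xi(x)=(x^{q^t},\ldots,x^{q^{t+r-1}})\in L^r$. The \emph{exchange} of $B$
consists of the following two disjoint sets of blocks in $B\oplus L^r$, where
$\eta$ runs over the low maps $L\to L^r$:
\[
\cE^+=\{\im(b+\eta-\xi)\},\qquad \cE^-=\{\im(b+\eta):\eta\ne0\}.
\]

\begin{lemma}\label{lem:exchange}
The sets $\cE^+$ and $\cE^-\cup\{B\}$ decompose the same set of $t$-subspaces,
so that $\partial B=\partial\cE^+-\partial\cE^-$. Blocks of $\cE^+$ meet $B$
in dimension at most $t$, and blocks of $\cE^-$ meet $B$ in dimension less
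than $t$.
\end{lemma}

\begin{proof}
By \eqref{eq:interp}, both sets decompose the set of $t$-subspaces that meet
$L^r$ trivially. The intersections with $B$ correspond to the kernels of
$\eta-\xi$ and $\eta$. These maps have a component that is a nonzero
polynomial of degree at most $q^t$ and $q^{t-1}$, respectively.
\end{proof}

\section{Four known theorems}\label{sec:tools}

The first theorem, due to Chandler, refines a rank formula of Frumkin and
Yakir~\cite{FY}. See the survey of Sin~\cite{Sin}.

\begin{theorem}\label{thm:diag}
Let $j\le s$ and $N\ge s+j$, and let $\ell$ be a prime not dividing $q$. Over
the $\ell$-adic integers, the inclusion matrix of $j$-subspaces versus
$s$-subspaces of $\F_q^N$ has a diagonal form with entries $\Gq{s-i}{j-i}$ of
multiplicity $\Gq{N}{i}-\Gq{N}{i-1}$, for $0\le i\le j$.
\end{theorem}

The second is the rounding theorem of Beck and Fiala~\cite{BF}.

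\begin{theorem}\label{thm:BF}
Let $A$ be a $0/1$ matrix with at most $K$ ones in each column. For every
vector $y$ with entries in $[0,1]$, there is a $0/1$ vector $x$ with
$\|Ax-Ay\|\le K$.
\end{theorem}

The last two are standard forms of the Chernoff bound and of the Lov\'asz
local lemma; see~\cite{AS}. The latter follows from the general local lemma on
giving each event twice its probability as its weight.

\begin{theorem}\label{thm:chernoff}
Let $Z_1,\ldots,Z_r$ be random variables in $[0,b]$, adapted to a filtration.
If the sum of their conditional expectations given the past is always at most
$y/6$, then $\Pr[\sum_i Z_i\ge y]\le2^{-y/b}$.
\end{theorem}

\begin{theorem}\label{thm:LLL}
Consider finitely many events, each determined by at most $8$ members of a
family of independent random variables. Suppose that, for each variable, the
probabilities of the events involving it add up to at most $1/32$. Then with
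positive probability none of the events occurs.
\end{theorem}

\section{Proof of the main result}\label{sec:main}

We begin with signed designs, which lead quickly to part (b). For the
remaining small indices, we construct a template that covers nearly all
$t$-subspaces. We then complete it to a signed design, and remove the negative
blocks by modifying the template.

\subsection{Signed designs}

The following two lemmas are proved in Section~\ref{sec:technical}. The first
produces signed solutions inside prescribed subspaces. The second controls
their size.

\begin{lemma}\label{lem:glue}
Let $X_1,\ldots,X_M$ be subspaces of $V$, any $t+2$ or fewer of which intersect
in dimension at least $2k$. Let $f$ be an integer combination of chains
$\one_X$, where each $X$ has dimension at least $k$ and lies in some $X_i$.
Suppose that $\partial_jf$ is divisible by $\Gq{k-j}{t-j}$ for all $j<t$. Then
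$f\in\cL(X_1)+\cdots+\cL(X_M)$.
\end{lemma}

\begin{lemma}\label{lem:light}
Let $X\subset V$ have dimension at least $2k$. There is a set $\cQ$ of blocks
in $X$ with $\|\partial\cQ\|\le\mu^{O(1)}$ such that every $f\in\cL(X)$ equals
$\partial c$ for a chain $c$ supported on $\cQ$ with
$\|c\|\le\mu^{O(1)}\|f\|$.
\end{lemma}

\subsection{Large indices}

Here we prove Theorem~\ref{thm:main}(b). The implied constants in this
subsection do not depend on $c_2$. Taking $c_2$ large, we may therefore assume
that each quantity $\mu^{O(1)}$ below is smaller than both $\lambda$ and
$q^{n/2}$. The complement of a simple design is a simple design, so we also
assume that $\delta=\lambda/\lmax\le1/2$. By \eqref{eq:div} and
Lemma~\ref{lem:glue} for the single subspace $V$, we have
$\lambda\one_V\in\cL(V)$.

\paragraph{Switches.}
Take $\cQ$ from Lemma~\ref{lem:light} with $X=V$. Choose an integer
$M=\mu^{O(1)}$ such that $\|c\|\le M$ in that lemma whenever $\|f\|\le K+1$.
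We claim that we can embed $2M$ copies of the exchange (with $r=1$) of each
$B\in\cQ$ into $V$, so that all the blocks of all the copies are distinct and
the set $\cS$ of these blocks satisfies $\|\partial\cS\|\le M'=\mu^{O(1)}$.

Embed the copies one at a time, stopping if some $t$-subspace has been covered
more than $M'$ times. Each time, choose a linear map $B\oplus L\to V$ that is
the identity on $B$, uniformly among those that are injective and repeat no
earlier block. At least half of all the linear extensions qualify. Indeed, a
random extension fails to be injective with probability at most $q^{2k-n}$.
Further, a block of the exchange has a $t$-subspace $S$ that contains its
intersection with $B$, and a vector of the block outside $S$ has a uniform
image given the images of $S$. So the probability that the map is injective
and repeats an earlier block is at most $2q^{kt}M'q^{k-n}$.

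Now fix a $t$-subspace $T$. At most $\mu^{O(1)}q^{(t-j)n}$ blocks $B\in\cQ$
meet $T$ in dimension $j$. A copy belonging to such a $B$ covers $T$ with
conditional probability at most $2q^{(2k-n)(t-j)}$, and covers it at most
twice. Hence the conditional expectations of the contributions to $T$ add up
to $\mu^{O(1)}$. For a suitable $M'$, Theorem~\ref{thm:chernoff} and a union
bound over $T$ show that with positive probability the process never stops.
This proves the claim.

For each $B\in\cQ$, take $\cE^+$ from $M$ of its copies and $\cE^-$ from the
other $M$. Call the resulting set $\cS_0$. By Lemma~\ref{lem:exchange},
switching sides in one copy changes $\partial\cS_0$ by $\pm\partial B$.
Therefore
\begin{equation}\label{eq:switch}
\text{if $f\in\cL(V)$ and $\|f\|\le K+1$, then
$\partial\cS_0+f=\partial\cS_1$ for some $\cS_1\subset\cS$.}
\end{equation}

\paragraph{Rounding.}
We correct the uniform fractional design in the manner of~\cite{GKLO,KSS}. Let
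$g=\delta\,\partial\cS-\partial\cS_0$, so that $\|g\|\le M'$. Average the chain
$c/m$ of Lemma~\ref{lem:decode} over all $H\supset T$. This gives real chains
$z_T$ with $\partial z_T=T$, which are permuted by $\GL(V)$. By symmetry, the
absolute values of the coefficients of any one block in all the $z_T$ add up
to at most $q^{O(kt)}\Gq nt/\Gq nk=q^{O(kt)}/\lmax$. Thus $z=\sum_Tg(T)z_T$
satisfies $\partial z=g$ and $\|z\|\le\mu^{O(1)}/\lmax$.

Let $y(B)=\delta+z(B)$ for $B\notin\cS$, and $y(B)=0$ for $B\in\cS$. Then
$0\le y\le1$ and
\[
\|\partial y+\partial\cS_0-\lambda\one_V\|\le M'\|z\|\le1 .
\]
By Theorem~\ref{thm:BF}, there is a set $\cD$ of blocks, disjoint from $\cS$,
such that $f=\lambda\one_V-\partial\cD-\partial\cS_0$ has $\|f\|\le K+1$.
Since $f\in\cL(V)$, we can take $\cS_1$ as in \eqref{eq:switch}. Then
$\cD\cup\cS_1$ is the required design. This proves part~(b).

\subsection{The template}

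By part (b) and complementation, it remains to prove part (a) for
$1\le\lambda\le\mu^{c_2}$. From now on, $c_2$ is fixed and $n\ge k^{c_1}$. We
take $c_1$ so large that $n$ exceeds any given constant and each quantity
$k^{O(1)}$ below is at most $n^{1/20}$. Then each quantity $\mu^{O(1)}$,
including $\lambda$, is at most $q^{n^{1/10}}$.

\paragraph{Tilings.}
Let $Y$ be an $L$-space with $\dim_LY=t$. A \emph{base map} is a low map
$\iota:L\to Y$ with $\Span{\iota(L)}=Y$. It is injective, and every low map
$L\to W$ equals $u\iota$ for a unique $u\in\Hom_L(Y,W)$. For
$\cA\subset\Hom_L(Y,W)$, let $\cT(\cA)$ be the set of $t$-subspaces
$T\subset Y\oplus W$ such that $\Span T$ is the graph of a member of $\cA$. A
\emph{tiling} of $\cA$ is a decomposition of $\cT(\cA)$ into blocks
$\im(\iota,\psi)$, where $\iota$ is a base map and $\psi:L\to W$ is linear.

Tilings obey a simple \emph{product rule}. If the blocks $\im(\iota,\psi)$ tile
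$\cA$, and $\mathcal B$ is any subset of $\Hom_L(Y,W')$, then the blocks
$\im(\iota,\psi,u\iota)$ with $u\in\mathcal B$ tile $\cA\times\mathcal B$. The
next lemma is the algebraic core of the construction. It is proved in
Section~\ref{sec:technical}.

\begin{lemma}\label{lem:tile}
There is an integer $w=k^{O(1)}$ for which the following hold.
\begin{itemize}
\item[\rm(i)] Some set $\cA_Y\subset\Hom_L(Y,L^w)$ of density at least
$1-q^{-1/2}$ has a tiling.
\item[\rm(ii)] Let $\dim_LW\ge w+a$, let $\iota$ be a base map, and let
$\zeta:L\to W$ have $L$-independent high coefficients. Then
$\im(\iota,\zeta)$ belongs to a tiling of some $\cA'\subset\Hom_L(Y,W)$.
\end{itemize}
\end{lemma}

Set
\[
D=\lceil n^{1/10}\rceil,\qquad R=\lceil n^{1/2}\rceil,\qquad
E=L^D\oplus(L^w)^D,\qquad U=L^{\lfloor(n-n^{1/3})/k\rfloor}.
\]
Then $\dim E\le n^{1/5}$ and $|E|^t\le q^{n^{1/4}}$. A \emph{flat} is an
$L$-subspace of $E$ of $L$-dimension at most $t$; there are at most $|E|^t$
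flats. Fix a set $\cA_Y$ for every $L$-subspace $Y\subset L^D$ with
$\dim_LY=t$. A flat is \emph{accepted} if it is the graph of an $L$-linear map
$(u_1,\ldots,u_D):Y\to(L^w)^D$ on such a $Y$, with $u_j\in\cA_Y$ for some $j$.
All other flats are \emph{rejected}. The span of $t$ independent uniform
vectors of $E$ is rejected with probability
\begin{equation}\label{eq:rho}
\rho\le Q^{t-D}+q^{-D/2}\le2q^{-D/2}.
\end{equation}
We call a linear map $X\to E\oplus E\oplus U$ \emph{generic} if the image of
each of its three components spans an $L$-space of $L$-dimension $\dim X$, and
all the flats of $L$-dimension $t$ inside the first of these three spans are
accepted. Generic maps are injective, and their restrictions are generic.

\paragraph{The tree.}
A \emph{node} of depth $i\le R$ is a sequence of flats
$\nu=(\Lambda_1,\ldots,\Lambda_i)$ in which $\Lambda_2,\ldots,\Lambda_i$ are
rejected. Write $\nu_j$ for its initial segment of length $j$. The empty
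sequence is the root, and the nodes of depth $R$ are the leaves. We attach a
linear map $\phi_\nu:V\to E$ to every node that is not a leaf, and write $\phi$
for the map at the root. Nodes of depth one receive two further linear maps
$\phi'_\nu:V\to E$ and $\chi_\nu:V\to U$. For a node of depth $i$, put
\[
X_\nu=\{x\in V:\ \phi_{\nu_{j-1}}(x)\in\Lambda_j\text{ for }1\le j\le i\},
\qquad
\pi_\nu=\begin{cases}
(\phi,\phi_\nu,\phi'_\nu,\chi_\nu)&\text{if } i=1,\\
(\phi_{\nu_0},\ldots,\phi_{\nu_i})&\text{if } 1<i<R.
\end{cases}
\]
A subspace of $V$ is \emph{generic for} a node $\nu$ of depth one if the
restriction of $(\phi_\nu,\phi'_\nu,\chi_\nu)$ to it is generic.

\begin{lemma}\label{lem:tree}
The maps can be chosen so that the following hold.
\begin{itemize}
\item[\rm(i)] Every $\pi_\nu$ is surjective, with kernel of dimension at least
$n^{1/3}/2$.
\item[\rm(ii)] For every $(t-1)$-subspace $J$, the sum of $|X_\nu|$ over the
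leaves $\nu$ with $J\subset X_\nu$ is at most $q^{n-2R/3}$.
\item[\rm(iii)] Let $\Lambda$ be a flat with $\dim_L\Lambda<t$, let
$X\subset V$, and let $0\le j\le2k-\dim X$. Choose $x\in E$ uniformly, and let
$\nu$ be the node $(\Lambda+Lx)$. Extend
$(\phi_\nu,\phi'_\nu,\chi_\nu)|_X$ to a linear map on $X\oplus\F_q^j$
uniformly at random. Then the extension is generic with probability at least
$1-q^{-D/4}$.
\end{itemize}
\end{lemma}

\begin{proof}
Choose all the maps independently and uniformly. We show that each property
holds with probability close to $1$.

(i) A random map from $V$ to a space of dimension $n-s$ fails to be surjective
with probability at most $q^{-s}$. There are at most $q^{n^{1/4}}$ nodes of
depth one, and these have $s\ge n^{1/3}/2$. There are at most $q^{n^{4/5}}$
other nodes, and these have $s\ge n/2$.

(ii) Give a node the weight $\omega(\nu)=\prod_j(|\Lambda_j|/|E|)$. This is at
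most $q^{-i}$ at depth $i$, and equals $|X_\nu|/q^n$ when (i) holds. Fix $J$,
and let $\Omega_i$ be the total weight of the nodes of depth $i$ with
$J\subset X_\nu$. Put $y_i=q^{D+1-i}|E|^t$. Clearly $\Omega_1\le y_1$.

Suppose that the maps at depths below $i$ have been exposed, and that
$\Omega_i\le y_i$. The nodes $\nu$ counted by $\Omega_i$ make independent
contributions to $\Omega_{i+1}$, namely
\[
\omega(\nu)\sum_{\Lambda\text{ rejected},\ \Lambda\supset\phi_\nu(J)}
|\Lambda|/|E|\ \le\ q^{-i}|E|^t .
\]
The expectation of this contribution is
$\omega(\nu)\sum_{\Lambda\text{ rejected}}(|\Lambda|/|E|)^t$. This is at most
$2\rho\,\omega(\nu)$, because $t$ uniform vectors of a flat span it with
probability at least $1/2$. As $12\rho\le1/q$ by \eqref{eq:rho},
Theorem~\ref{thm:chernoff} gives $\Omega_{i+1}\le y_{i+1}$ except with
probability $2^{-q^D}$. Take a union bound over $i$ and $J$, and note that
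$y_R\le q^{-2R/3}$.

(iii) Fix $\Lambda$, $X$, and $j$. For each $\nu$, the conditional probability
of failure depends only on the three maps at $\nu$. Its mean over these maps is
the probability that a uniformly random map on $X\oplus\F_q^j$ is not generic,
which is at most $3Q^{2k}/|E|+Q^{2kt}\rho\le q^{-D/3}$. Each node equals
$(\Lambda+Lx)$ with probability at most $Q^t/|E|\le q^{-D}$. So the total
probability of failure is a sum of independent variables in $[0,q^{-D}]$ with
mean at most $q^{-D/3}$. By Theorem~\ref{thm:chernoff}, it exceeds $q^{-D/4}$
with probability at most $2^{-q^{D/2}}$. There are only $q^{O(kn)}$ triples
$(\Lambda,X,j)$.
\end{proof}

Fix maps as in Lemma~\ref{lem:tree}. A $t$-subspace $T$ \emph{reaches}
$\nu=(\Lambda_1,\ldots,\Lambda_i)$ if $\Span{\phi_{\nu_{j-1}}(T)}=\Lambda_j$
for all $j\le i$. It \emph{stops} at $\nu$ if, in addition, $1\le i<R$ and
$\Span{\phi_\nu(T)}$ is accepted. Every $T$ either stops at exactly one node
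or reaches exactly one leaf, but not both. Let $\cR$ be the set of
$t$-subspaces that reach a leaf.

\paragraph{The blocks.}
Let $\nu$ have depth $i$, where $1\le i<R$. Inside the target of $\pi_\nu$,
consider the copy of $E$ that belongs to $\phi_\nu$. Choose an $L$-subspace
$Y$ of its summand $L^D$ with $\dim_LY=t$, and choose one of its summands
$L^w$, say the $j$-th. Let $u$ be an $L$-linear map from $Y$ to the sum of all
the remaining summands of the target. We require that the components of $u$ in
the first $j-1$ summands $L^w$ of this copy of $E$ lie outside $\cA_Y$, and
that for each $h\le i$ the component belonging to $\phi_{\nu_{h-1}}$ has image
$\Lambda_h$. We call the set $\cT(\cA_Y\times\{u\})$ a \emph{cell} of $\nu$.

The cells of $\nu$ are disjoint, and $T$ stops at $\nu$ if and only if
$\pi_\nu(T)$ is a $t$-subspace belonging to one of them. Decompose each cell by
the product rule, and let $\cD(\nu)$ be the set of all the blocks obtained.
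For each $\nu$ and each block of $\cD(\nu)$, choose $\lambda$ different lifts
along $\pi_\nu$; Lemma~\ref{lem:tree}(i) provides enough of them. Let $\cD_s$
be the union of all the $s$-th lifts. Then $\cD_1,\ldots,\cD_\lambda$ are
disjoint sets of blocks, and
\begin{equation}\label{eq:template}
\partial\cD_s=\one_V-\cR\qquad\text{for } s=1,\ldots,\lambda .
\end{equation}
These sets form the template. The next lemma completes it to a signed design.

\begin{lemma}\label{lem:signed}
There is a sum $\Phi$ of terms $\pm B$, where the $B$ are blocks, such that
$\partial\Phi=\lambda\cR$ and, for $j<t$, each $j$-subspace lies in at most
$q^{(t-j)n-R/2}$ terms.
\end{lemma}

\begin{proof}
For a leaf $\nu$, let $N_\nu$ be the common kernel of
$\phi_{\nu_0},\ldots,\phi_{\nu_{R-1}}$. It lies in $X_\nu$, and has codimension
at most $Rn^{1/5}$. Hence any $t+2$ of the spaces $N_\nu$ intersect in
dimension at least $2k$. If $T$ reaches $\nu$ then $T\subset X_\nu$, and
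whether it does depends only on $T+N_\nu$. By M\"obius inversion, the set of
$T$ reaching $\nu$ is an integer combination of chains $\one_X$ with
$N_\nu\subset X\subset X_\nu$. Moreover, $\lambda\cR$ satisfies the
divisibility hypothesis of Lemma~\ref{lem:glue}, by \eqref{eq:div},
\eqref{eq:dd}, and \eqref{eq:template}. Thus $\lambda\cR=\sum_\nu f_\nu$ with
$f_\nu\in\cL(X_\nu)$, the sum being over the leaves.

By Lemma~\ref{lem:decode}, we may transfer $mT$ between any two chains $f_\nu$
whose spaces contain $T$. So we can arrange that the coefficients of $T$ in
these chains differ by at most $m$. They add up to $0$ or $\lambda$, whence
$\|f_\nu\|\le\lambda+m$. Apply Lemma~\ref{lem:light} to each $f_\nu$, and let
$\Phi$ be the sum of the resulting chains. A $(t-1)$-subspace $J$ lies in at
most $\mu^{O(1)}\sum_{X_\nu\supset J}|X_\nu|\le q^{n-R/2}$ terms, by
Lemma~\ref{lem:tree}(ii). For smaller subspaces, sum over the $J$ that contain
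them.
\end{proof}

\subsection{Absorbing one block}

The following lemma allows us to trade part of $\cD_1$ for a set of blocks
that includes a prescribed one.

\begin{lemma}\label{lem:absorb}
Let $b:L\to B$ be an isomorphism onto a block of $V$ such that $\phi b$ is
low. Suppose that $B$ is generic for the node $\nu=(\Span{\phi(B)})$. Then
there are sets of blocks $\cN_B\subset\cD_1$ and $\cP_B\ni B$ with
$\partial\cN_B=\partial\cP_B$, such that $\cP_B$ is disjoint from
$\cD_2,\ldots,\cD_\lambda$. Every $t$-subspace $T$ that they cover stops at
$\nu$, and $\Span{\chi_\nu(T)}$ is an $L$-subspace of $\Span{\chi_\nu(B)}$ of
$L$-dimension $t$.
\end{lemma}

\begin{proof}
We first work in the target of $\pi_\nu$. Write $\pi_\nu b=(\beta,\zeta)$,
where $\beta=(\phi,\phi_\nu,\chi_\nu)b$ and $\zeta=\phi'_\nu b$. By genericity,
each of $\phi_\nu b$, $\zeta$, and $\chi_\nu b$ has $k$ coefficients that are
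independent over $L$. Let $P$ be the $L$-span of the high coefficients of
$\beta$, and let $\beta^\circ$ be the low map obtained by deleting them. Note
that $P$ has zero $\phi$-component. As $\eta$ runs over the low maps $L\to P$,
consider the blocks
\[
B_\eta=\im(\beta+\eta,\zeta),\qquad B^\circ_\eta=\im(\beta^\circ+\eta,\zeta).
\]
They have dimension $k$, as their $\chi_\nu$-components show. Since
$\beta-\beta^\circ$ takes values in $P$, it follows from \eqref{eq:interp} that
\begin{equation}\label{eq:trade1}
\sum_\eta\partial B_\eta=\sum_\eta\partial B^\circ_\eta .
\end{equation}

Fix $\eta$. The $\phi$-component of the low map $\beta^\circ+\eta$ spans
$\Span{\phi(B)}$. Its $\phi_\nu$-component spans a flat of $L$-dimension $t$
inside $\Span{\phi_\nu(B)}$, which is accepted. So, after reordering the
summands, $\beta^\circ+\eta=(\iota,u_j\iota,u\iota)$. Here $\iota$ is a base
map into some $Y\subset L^D$, the map $u_j$ is the first of the $D$ components
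that lies in $\cA_Y$, and $u$ collects the remaining components. Apply
Lemma~\ref{lem:tile}(ii) to $\iota$ and $\zeta$, with $W=E$, and consider the
set
\[
\cT_\eta=\cT(\cA_Y\times\{u\}\times\cA').
\]
It can be decomposed in two ways. First, it is a union of cells of $\nu$, one
for each member of $\cA'$. So it is decomposed by a set
$\cN_\eta\subset\cD(\nu)$. Second, we may apply the product rule to the tiling
of $\cA'$. This gives a decomposition $\cP_\eta$ that contains $B^\circ_\eta$.

The $\chi_\nu$-component of every member of $\cT_\eta$ has the same $L$-span as
that of $\beta^\circ+\eta$. This span has $L$-dimension $t$, lies in
$\Span{\chi_\nu(B)}$, and determines $\eta$. Hence the sets $\cT_\eta$ are
disjoint. By \eqref{eq:trade1}, their union is decomposed both by
$\sum_\eta\cN_\eta$ and by $\sum_\eta(\cP_\eta-B^\circ_\eta+B_\eta)$. The
second decomposition contains $B_0=\pi_\nu(B)$.

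Now lift these two decompositions to $V$, obtaining $\cN_B$ and $\cP_B$. For a
block in $\cD(\nu)$, use its lift in $\cD_1$. The block $B_0$ is not in
$\cD(\nu)$, because its $\chi_\nu$-component has $L$-rank $k>t$; for it, use
the lift that contains $B$. For every other block, use any lift.
\end{proof}

\subsection{Putting it all together}

It remains to replace $\Phi$ by a chain whose negative blocks can all be
absorbed at once. We do so in a larger space
$V\oplus\bigoplus_\gamma F_\gamma$, which we then map back to $V$ at random.

\paragraph{Three rounds of exchanges.}
To \emph{exchange} a term $\pm B$ means to choose an isomorphism $b:L\to B$,
adjoin a new summand $L^a$ to the ambient space, and replace the term by
$\pm(\cE^+-\cE^-)$, with $r=a$. This does not change the image under
$\partial$.

In the first round, exchange every term of $\Phi$. By
Lemma~\ref{lem:exchange}, the resulting chain has the following property:
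\begin{equation}\label{eq:inv}
\begin{array}{l}
\text{each block meets $V$ in dimension at most $t$, and each $t$-subspace}\\
\text{not contained in $V$ lies in at most one negative block.}
\end{array}
\end{equation}

Since $\lambda\cR\ge0$, each $t$-subspace $T\subset V$ lies in at least as many
positive blocks as negative ones. Match each negative block $B^-\supset T$ with
its own positive block $B^+\supset T$. The two come from different exchanges,
so $B^+\cap B^-=T$. In the second round, exchange both members of every matched
pair. Each of the two exchanges has exactly one block through $T$, and these
two blocks have opposite signs. Identify them by an isomorphism that fixes $T$
pointwise; that is, factor out the differences of corresponding vectors. The
two blocks now cancel. The quotient map is injective on the old ambient space
plus either new summand, and the two spaces $B^\pm\oplus L^a$ now intersect
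exactly in the cancelled block. Therefore \eqref{eq:inv} still holds. In
addition, every negative block now meets $V$ in dimension less than $t$.

In the third round, exchange every negative block. Call the resulting chain
$\Psi$. It satisfies $\partial\Psi=\lambda\cR$ and \eqref{eq:inv}, and its
negative blocks meet $V$ in dimension less than $t$. In particular, no two
negative blocks share a $t$-subspace.

There is one summand $F_\gamma=L^a$ for each exchange in the first or third
round. For each matched pair, let $F_\gamma$ be a complement of $B^++B^-$ in
the sum of the two spaces $B^\pm\oplus L^a$. We say that a block of $\Psi$
\emph{uses} the summands created with it and with its ancestors, where both
members of a matched pair count as ancestors of the blocks that replace them.
A block uses at most four summands, and lies in the sum of these and $V$. An
exchange has at most $2Q^{ta}$ blocks, so each summand is used by
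$q^{k^{O(1)}}$ blocks. Two blocks are \emph{related} if they use a common
summand; in particular, each block is related to itself.

The intersection of a block with $V$ lies in a term of $\Phi$ from which it
descends. By Lemma~\ref{lem:signed}, for each $J\subset V$ of dimension $j<t$,
\begin{equation}\label{eq:load}
\text{at most $q^{(t-j)n-R/3}$ blocks of $\Psi$ meet $V$ exactly in $J$.}
\end{equation}

\paragraph{The random map.}
We define a linear map $\theta$ from the large space to $V$. It is the identity
on $V$, and is uniformly random on the summands of the first two rounds.
Consider a summand $L^a$ of the third round, created by exchanging $\im b$. Let
$e_0,\ldots,e_{k-1}\in E$ be the coefficients of $\phi\theta b$. On this
summand, choose $\theta$ uniformly subject to
\begin{equation}\label{eq:theta}
\phi\theta(x_t,\ldots,x_{k-1})=x_te_t+\cdots+x_{k-1}e_{k-1}.
\end{equation}
We do this by composing the right-hand side with a fixed section of $\phi$, and
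adding an independent uniform linear map into $\ker\phi$. Thus there is one
independent random variable for each summand, and the restriction of $\theta$
to a block depends only on the variables of the summands that it uses. Given
$\phi\theta$, the map $\theta$ is uniform among the linear maps that are
compatible with it and are the identity on $V$.

Let $B=\im(b+\eta-\xi)$ be a negative block of $\Psi$. By \eqref{eq:theta}, the
map $\phi\theta(b+\eta-\xi)$ is low. Its coefficients are
$e_j+\sum_{i\ge t}\eta_{ji}e_i$ for $j<t$, where the $\eta_{ji}\in L$ are the
coordinates of the coefficients of $\eta$. Let $\nu(B)$ be the node
$(\Span{\phi\theta(B)})$.

We need the distribution of this node. The $e_i$ are the images of a fixed
$L$-basis of $L\otimes\im b$ under the $L$-linear extension of $\phi\theta$.
This extension is uniformly random, apart from its fixed values on
$L\otimes(V\cap\im b)$. So $\Span{\phi\theta(B)}$ is the image of a fixed
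$L$-subspace $\Xi\subset L\otimes\im b$ with $\dim_L\Xi=t$. Since
$\dim(V\cap\im b)<t$, some $L$-hyperplane of $\Xi$ contains
$\Xi\cap(L\otimes V)$. Conditionally on the values on this hyperplane,
\begin{equation}\label{eq:node}
\nu(B)=(\Lambda+Lx),\quad\text{where $\Lambda$ is fixed, $\dim_L\Lambda<t$,
and $x$ is uniform in $E$.}
\end{equation}

\paragraph{The bad events.}
There are two kinds. For a negative block $B$ and any block $B'$ related to
it, the event of the first kind is that $(\phi_\nu,\phi'_\nu,\chi_\nu)\theta$
is not generic on $B+B'$, where $\nu=\nu(B)$. Given $\phi\theta$, this map is a
uniform extension of its restriction to $(B+B')\cap V$, because $\pi_\nu$ is
surjective. By \eqref{eq:node} and Lemma~\ref{lem:tree}(iii), the event has
probability at most $q^{-D/4}$.

For two unrelated negative blocks $B$ and $B'$, the event of the second kind is
that they have the same node $\nu$ and
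\begin{equation}\label{eq:clash}
\dim_L\bigl(\Span{\chi_\nu\theta(B)}\cap\Span{\chi_\nu\theta(B')}\bigr)\ge t .
\end{equation}
Fix $B$ and condition on its variables. This determines $\nu=\nu(B)$, and at
most $Q^{kt}$ subspaces $\Theta\subset\Span{\chi_\nu\theta(B)}$ of
$L$-dimension $t$. On an unrelated negative block $B'$, the map
$\chi_\nu\theta$ is a uniform extension of the restriction of $\chi_\nu$ to
$J=B'\cap V$. So the probability that
$\Theta\subset\Span{\chi_\nu\theta(B')}$ depends only on $J$. We bound its sum
over all $j$-subspaces $J$ by summing over all $j$-tuples of vectors of $V$.
The result is $q^{jn}$ times the probability that $\Theta$ lies in the span of
$k$ uniform vectors of $U$, and is therefore at most $q^{jn}Q^{kt}|U|^{-t}$. By
\eqref{eq:load}, the probabilities of the events of the second kind involving
$B$ add up to at most
\[
t\,Q^{2kt}\,q^{-R/3}\bigl(q^n/|U|\bigr)^t
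\le t\,Q^{2kt}\,q^{-R/3+2tn^{1/3}}\le q^{-R/4}.
\]

Each event involves at most eight variables. The probabilities of the events
that involve a given variable add up to at most
$q^{k^{O(1)}}(q^{-D/4}+q^{-R/4})\le1/32$. By Theorem~\ref{thm:LLL}, we can fix
$\theta$ so that no bad event occurs.

\paragraph{The design.}
Every positive block of $\Psi$ has a $t$-subspace that is not contained in $V$.
As $\partial\Psi$ vanishes there, it shares this subspace with a negative
block, and the two blocks are related. Since no event of the first kind occurs,
$\theta$ is injective on every block of $\Psi$. Hence $\theta\Psi$ is a
$k$-chain in $V$ with $\partial(\theta\Psi)=\lambda\cR$.

Lemma~\ref{lem:absorb} applies to $\theta B$ for every negative block $B$ of
$\Psi$. We claim that the sets $\cN_{\theta B}$ are disjoint. By that lemma, it
is enough to rule out \eqref{eq:clash} for distinct negative blocks with the
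same node. For unrelated blocks, this is an event of the second kind. For
related blocks, genericity on $B+B'$ shows that the left-hand side of
\eqref{eq:clash} equals $\dim(B\cap B')$, which is less than $t$. This proves
the claim. It follows that the chain
\[
\cD=\cD_1+\theta\Psi+\sum_{B\text{ negative}}
\bigl(\cP_{\theta B}-\cN_{\theta B}\bigr)
\]
has nonnegative coefficients. It satisfies
$\partial\cD=(\one_V-\cR)+\lambda\cR$.

Every block of $\cD$ contains a $t$-subspace outside $\cR$. For a positive
block of $\theta\Psi$, take the one that it shares with a negative block. Such
a subspace is covered only once, so $\cD$ has no repeated blocks.

Finally, $\cD$ is disjoint from $\cD_2,\ldots,\cD_\lambda$. Only the blocks
$\theta B'$ with $B'$ positive need to be checked. Such a block contains a
$t$-subspace that stops at $\nu=\nu(B)$, for a related negative block $B$. A
template block through this subspace has an image of $L$-rank at most $t$
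under $\chi_\nu$, whereas $\chi_\nu\theta(B')$ has $L$-rank $k$.

By \eqref{eq:template}, the set $\cD\cup\cD_2\cup\cdots\cup\cD_\lambda$ is a
simple $t$-$(n,k,\lambda)$ design over $\F_q$. This completes the proof of
Theorem~\ref{thm:main}.

\section{Proof of the technical lemmas}\label{sec:technical}

We now supply the proofs of Lemmas~\ref{lem:glue}, \ref{lem:light},
and~\ref{lem:tile}.

\subsection{Proof of Lemma~\ref{lem:glue}}

It is enough to show, for each prime $\ell$, that $\sum_i\cL(X_i)$ contains
$df$ for some integer $d$ coprime to $\ell$. The sum of all the blocks in $X$
is mapped by $\partial$ to $\Gq{\dim X-t}{a}\one_X$, and this coefficient is
$1$ modulo $q$. This settles the case $\ell\mid q$. From now on, let
$\ell\nmid q$, and let chains have coefficients in the localization
$\Z_{(\ell)}$.

Write $C_s(X)$ for the module of $s$-chains in $X$. Let $C^i_s(X)$ consist of
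those killed by $\partial_0,\ldots,\partial_{i-1}$, and put
$Z_i(X)=C_i^i(X)$. By \eqref{eq:dd}, $\partial_i$ maps $C_s^i$ into $Z_i$, and
its kernel there is $C_s^{i+1}$.

\begin{lemma}\label{lem:onto}
If $j\le s\le k$ and $\dim X\ge2k$, then $\partial_j$ maps $C^j_s(X)$ onto
$Z_j(X)$.
\end{lemma}

\begin{proof}
We use induction on $j$, and compute the index of $I=\partial_jC_s$ in $C_j$ in
two ways. Let $N=\dim X$ and $r_i=\Gq Ni-\Gq N{i-1}$. By
Theorem~\ref{thm:diag}, the module $Z_i$, which is the kernel of
$\partial_{i-1}$ on $C_i$, has rank $r_i$. By the same theorem, the index of
$I$ is the $\ell$-part of $\prod_{i<j}\bigl(\Gq{s-i}{j-i}\bigr)^{r_i}$.

On the other hand, \eqref{eq:dd} gives $I\cap C_j^i=\partial_jC_s^i$ for
$i\le j$. For $i<j$, the induction hypothesis shows that $\partial_i$ maps
$C_j^i$ onto $Z_i$, and maps $I\cap C_j^i$ onto $\Gq{s-i}{j-i}Z_i$. So the
quotients $C_j^i/C_j^{i+1}$ with $i<j$ already account for the whole index.
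Hence $\partial_jC_s^j=I\cap Z_j=Z_j$.
\end{proof}

Call a chain \emph{covered} if every subspace in its support lies in some
$X_i$.

\begin{lemma}\label{lem:covered}
For $j\le t$, every covered chain in $Z_j(V)$ belongs to $\sum_iZ_j(X_i)$.
\end{lemma}

\begin{proof}
Let $G$ be one of the functors $C_j^i$, or a quotient $C_j^i/C_j^{i'}$. Form
the Mayer--Vietoris complex
\[
\cdots\longrightarrow\bigoplus_{i_0<i_1}G(X_{i_0}\cap X_{i_1})
\longrightarrow\bigoplus_{i_0}G(X_{i_0})\longrightarrow G(V)\longrightarrow0
\]
with the usual alternating signs and with $G(V)$ in degree $-1$. Denote its
homology by $H_h(G)$. For $G=C_j$, the complex is a direct sum, over the
$j$-subspaces $J$, of the augmented chain complexes of the simplices on
$\{i:J\subset X_i\}$. Therefore $H_h(C_j)=0$ for $h\ge0$. Homology in degrees
$h\le t$ involves only intersections of at most $t+2$ subspaces. In these
degrees, Lemma~\ref{lem:onto} gives $H_h(C_j^i/C_j^{i+1})\cong H_h(Z_i)$.

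We show by induction on $j$ that $H_h(Z_j)=0$ for $0\le h\le t-j$, and that
$H_{-1}(Z_j)\to H_{-1}(C_j)$ is injective. The functor $C_j/Z_j$ is filtered by
the quotients $C_j^i/C_j^{i+1}$ with $i<j$. By the induction hypothesis,
$H_h(C_j/Z_j)=0$ for $0\le h\le t-j+1$; this is trivial for $j=0$. Both
assertions now follow from the exact sequence
\[
H_{h+1}(C_j/Z_j)\longrightarrow H_h(Z_j)\longrightarrow H_h(C_j).
\]
Injectivity in degree $-1$ is precisely the statement of the lemma.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:glue}]
The chain $f$ is covered and lies in $C_t^0(V)$. Suppose that $f\in C_t^j(V)$
for some $j\le t$. By the divisibility hypothesis, which is trivial for $j=t$,
the chain $z=\partial_jf/\Gq{k-j}{t-j}$ is a covered member of $Z_j(V)$. By
Lemmas~\ref{lem:covered} and~\ref{lem:onto}, we have $z=\sum_i\partial_jc_i$
with $c_i\in C_k^j(X_i)$. In view of \eqref{eq:dd}, the chain
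$f-\sum_i\partial c_i$ lies in $C_t^{j+1}(V)$. It is again covered, and again
satisfies the divisibility hypothesis. After $t+1$ such steps we arrive in
$C_t^{t+1}(V)=0$.
\end{proof}

\subsection{Proof of Lemma~\ref{lem:light}}

Let $A$ be the number of $t$-subspaces of $X$, and let
$s=\lceil2K^2\log_2m\rceil$. Following~\cite{KSS,Kee24}, we select blocks of
$X$ greedily. Call a $t$-subspace \emph{full} once it lies in $s$ selected
blocks. As long as possible, select a block $B$ that contains no full subspace
and for which $\partial B$ is not generated, modulo $m$, by the images of the
earlier blocks. Each step at least doubles a subgroup of $(\Z/m\Z)^A$, so there
are at most $A\log_2m$ steps. At the end, the proportion of full subspaces is
at most $K\log_2m/s\le1/(2K)$. Hence at least half of all the blocks contain no
full subspace, and their images under $\partial$ are generated modulo $m$.

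Take the union $\cQ_0$ of $\lceil kn\log_2q\rceil+1$ independent random
translates of the selected set under $\GL(X)$. By a union bound, these can be
chosen so that $\cQ_0$ generates $\partial B$ modulo $m$ for every block $B$ in
$X$. Clearly $\|\partial\cQ_0\|\le\mu^{O(1)}$.

Next, for each $t$-subspace $T$ of $X$, choose a $(k+t)$-space $H_T$ with
$T\subset H_T\subset X$, uniformly and independently. By symmetry, a given
$t$-subspace lies in $\Gq{k+t}{t}$ of these spaces on average. By
Theorem~\ref{thm:chernoff}, we can arrange that each $t$-subspace lies in at
most $\mu^{O(1)}$ of them. Let $\cQ$ consist of $\cQ_0$ and all the blocks in
all the $H_T$. Then $\|\partial\cQ\|\le\mu^{O(1)}$.

Let $f\in\cL(X)$ be nonzero. Write $f=\partial c_0+mg$, where $c_0$ is
supported on $\cQ_0$ and $\|c_0\|<m$. Then $\|g\|\le\|f\|+\mu^{O(1)}$. Now
express each term $mT$ of $mg$ by means of Lemma~\ref{lem:decode} inside $H_T$.
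A block lies in at most $\mu^{O(1)}$ of the spaces $H_T$, so the resulting
chain has the required bound.\qed

\subsection{Proof of Lemma~\ref{lem:tile}}

Write $F$ for $L$ regarded merely as a $k$-dimensional space over $\F_q$, and
let $\Tr:L\to\F_q$ be the trace. Let $T$ be a $t$-subspace of $Y$ with
$\Span T=Y$, so that we may identify $Y$ with $L\otimes T$. By
\eqref{eq:interp}, the base maps $\iota:F\to Y$ whose image contains $T$
correspond bijectively to the injections $\kappa:T\to F$, through the relation
$\iota\kappa=\mathrm{id}_T$. Let
\[
\hat\kappa=1\otimes\kappa\ \in\ \Hom_L(Y,L\otimes F).
\]
The idea is to use the extra coordinates $L^w$ to record $\kappa$, so that a
$t$-subspace lying over $T$ determines its base map. For this we need an
encoding that is linear in $\hat\kappa$, and whose set of values is large and
does not depend on $T$.

\begin{lemma}\label{lem:encode}
There are a space $\Sigma$ of dimension $k^{O(1)}$, a subset
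$\Sigma'\subset\Sigma$ of density at least $1-q^{-1/2}$, and a family of
$\F_q$-linear maps $\alpha_s:\Hom_L(Y,L\otimes F)\to\Sigma$ with the following
property. For every $T$ as above, the map
$(\kappa,s)\mapsto\alpha_s(\hat\kappa)$ is a bijection onto $\Sigma'$, where
$\kappa$ ranges over the injections $T\to F$.
\end{lemma}

\begin{proof}
Let $L'=\F_{q^{k+1}}$ and $X=(L')^t$. Embed $F$ linearly in $L'$, and consider
the map
\[
L'\otimes F\to X,\qquad c\otimes x\mapsto(cx,cx^q,\ldots,cx^{q^{t-1}}).
\]
Its restriction to $L'\otimes S$ is bijective for every $t$-subspace
$S\subset F$, since Moore matrices are invertible. Now choose a linear
isomorphism $L'\cong\F_q\oplus L$. The map splits into an embedding of $F$ in
$X$, which we treat as an inclusion, and a linear map $\sigma:L\otimes F\to X$.
We have
\begin{equation}\label{eq:complement}
X=S\oplus\sigma(L\otimes S)\qquad\text{for every $t$-subspace } S\subset F .
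\end{equation}
Let $z:X\to X/F$ be the quotient map. Regard
$\Gamma=\{\gamma\in\GL(X):z\gamma=z\}$ as a subgroup of $\GL_L(L\otimes X)$.

The index $s$ runs over the triples $(A_1,A_2,e)$, where
$A_1\in\GL_{\F_q}(Y)$, $A_2\in\End_L(Y)$, and $e$ belongs to a fixed set of
representatives of the cosets $e\Gamma$ in $\GL_L(L\otimes X)$. For
$y\in\Hom_L(Y,L\otimes F)$, define a linear map $g:Y\to X$ by
\[
g=\sigma\,y\,A_1+(\Tr\otimes1)\,y\,A_2 ,
\]
and put $\alpha_s(y)=(h,G)$, where
\[
h=zg:\ Y\to X/F,\qquad
G=e\circ(y,\,1\otimes g):\ Y\oplus(L\otimes Y)\to L\otimes X .
\]
Both components are $\F_q$-linear in $y$. Let $\Sigma$ be the space of all
pairs $(h,G)$ of maps between these spaces, with $h$ linear over $\F_q$ and $G$
linear over $L$. Let $\Sigma'$ consist of the pairs in which $h$ is surjective
and $G$ is invertible. We have $\dim Y-\dim X/F=a\ge1$, and the domain and
target of $G$ both have $L$-dimension $t(k+1)$. So the density of $\Sigma'$ is
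at least
\[
\Bigl(1-\frac1{q^2-q}\Bigr)\Bigl(1-\frac1{q^2-1}\Bigr)\ \ge\ 1-q^{-1/2}.
\]

Fix $T$, and take $y=\hat\kappa$. By \eqref{eq:complement}, the map
$\sigma\hat\kappa$ is an isomorphism from $Y$ onto a complement of $\kappa(T)$
in $X$. Also, $(\Tr\otimes1)\hat\kappa A_2=\kappa(\Tr\otimes1)A_2$ runs once
through all the linear maps $Y\to\kappa(T)$ as $A_2$ varies. It follows that
\[
(\kappa,A_1,A_2)\ \longmapsto\ \tau=(\kappa,g)
\]
is a bijection onto the set of isomorphisms $\tau:T\oplus Y\to X$ with
$\tau(T)\subset F$. Such an isomorphism satisfies $z\tau=(0,h)$ with $h$
surjective. Conversely, for each surjective $h$, the isomorphisms with
$z\tau=(0,h)$ form a single regular orbit of $\Gamma$. As $\tau$ runs over this
orbit and $e$ runs over the coset representatives, $G=e\circ(1\otimes\tau)$
runs exactly once through all the invertible maps.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:tile}]
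(i) Identify $\Sigma$ with $\F_q^d$. Put $w=td$, and identify $L^w$ with $Y^d$.
Define
\[
v:\Hom_L(Y,Y^d)\to\Sigma,\qquad
v(u_1,\ldots,u_d)=(\Tr\tr u_1,\ldots,\Tr\tr u_d),
\]
where $\tr$ is the trace of an $L$-endomorphism of $Y$. This is a linear
surjection, so $\cA_Y=v^{-1}(\Sigma')$ has the required density.

The trace pairing between $\Hom_L(L\otimes F,Y)$ and $\Hom_L(Y,L\otimes F)$ is
nondegenerate. Hence for each $s$ there is an $L$-linear map
$\hat\psi_s:L\otimes F\to Y^d$ with $v(\hat\psi_sy)=\alpha_s(y)$ for all $y$.
Let $\psi_s(x)=\hat\psi_s(1\otimes x)$. We claim that the blocks
\begin{equation}\label{eq:blocks}
\im(\iota,\ \psi_s+u'\iota),\qquad
\text{where $\iota$ is a base map, $s$ is arbitrary, and } u'\in\ker v,
\end{equation}
tile $\cA_Y$. Every $t$-subspace of such a block projects onto a $t$-subspace
$T$ that spans $Y$. Conversely, a $t$-subspace lying over such a $T$ is the
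graph of $u|_T$ for a unique $u\in\Hom_L(Y,Y^d)$. It lies in the block
\eqref{eq:blocks} if and only if $\iota$ corresponds to an injection
$\kappa:T\to F$ and $u=\hat\psi_s\hat\kappa+u'$. So the number of blocks that
contain it is the number of pairs $(\kappa,s)$ with
$\alpha_s(\hat\kappa)=v(u)$. By Lemma~\ref{lem:encode}, this number is $1$ if
$u\in\cA_Y$, and $0$ otherwise.

(ii) Let $\xi(x)=(x^{q^t},\ldots,x^{q^{k-1}})\in L^a$. Replace each block
$\im(\iota',\psi)$ in \eqref{eq:blocks} by all the blocks
$\im(\iota',\psi,\xi+\eta)$, where $\eta:L\to L^a$ is low. By
\eqref{eq:interp}, this gives a tiling of $\cA_Y\times\Hom_L(Y,L^a)$. It
contains a block $\im(\iota,\psi,\xi)$ with the given base map $\iota$. The
high coefficients of $(\psi,\xi)$ are independent over $L$, because those of
$\xi$ are. Hence some injective $L$-linear map $A:L^{w+a}\to W$ carries them to
the high coefficients of $\zeta$. The difference $\zeta-A(\psi,\xi)$ is low, so
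it equals $u\iota$ for some $u\in\Hom_L(Y,W)$. The injective $L$-linear map
$(y,x)\mapsto(y,\,uy+Ax)$ carries our tiling to a tiling of
\[
\cA'=u+A\circ\bigl(\cA_Y\times\Hom_L(Y,L^a)\bigr),
\]
and carries $\im(\iota,\psi,\xi)$ to $\im(\iota,\zeta)$.
\end{proof}

\end{document}
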